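\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,body={160mm,235mm},centering]{geometry}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{cor}[THM]{Corollary}
\theoremstyle{remark}
\newtheorem{REM}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}\def\P{\mathbb P}
\def\fg{\mathfrak g}\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\eps{\varepsilon}\def\vp{\varphi}\def\d{\,\mathrm d}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
\title[Covariant Laplacians with white noise magnetic field]{On Lifshitz tails and heat kernel estimates for covariant Laplacians with white noise magnetic field}
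\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the magnetic Laplacian on $\R^3$ with white noise magnetic field, and its analogue for any compact gauge group, as a renormalized self-adjoint operator. We prove that its integrated density of states and the distribution function of its Dirichlet ground state energy lie, at energy $-\lambda$, between $e^{-C\lambda^{3/2}}$ and $e^{-c\lambda^{3/2}}$. For a white noise electric potential the exponent is $1/2$. As a consequence, the heat kernel has moments of all orders at all times, these moments obey Gaussian bounds, and the ground state energy in a ball of radius $R$ is of order $-(\log R)^{2/3}$. On the two-dimensional torus, in the abelian case, we show that the tail is doubly exponential and find the exact inner rate. The proofs treat the singular part of the field as a perturbation of a covariant Laplacian with large variable coefficients.
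\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the problem and related literature}
Consider on $L^2(\R^3;\C^N)$ the \textit{formal} operator
\begin{equation}\label{formal}
H=\nabla_A^*\nabla_A-\infty,\qquad \nabla_{A,i}=\partial_i+A_i ,
\end{equation}
where $A$ is a divergence-free Gaussian free field with values in a Lie algebra $\fg$ of anti-Hermitian matrices. For $\fg=i\R$, $A$ is the Euclidean Maxwell field in the Coulomb gauge, and the magnetic field $\curl A$ is a divergence-free white noise. For general $\fg$, $A$ is the Gaussian approximation of the three-dimensional Yang--Mills field, for which we refer to \cite{CCHS}.

The first order coefficient of \eqref{formal} has H\"older regularity just below $-1/2$. The potential $A\cdot A$, after Wick ordering, has regularity just below $-1$. The operator $\nabla_A^*\nabla_A$ is formally non-negative, but an infinite constant has been subtracted from it. We ask whether \eqref{formal} exists, and how much of the positivity survives.

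For the Anderson Hamiltonian $-\Delta+\xi$, with $\xi$ a white noise in dimension three, the answers are known. The operator is constructed in \cite{Lab,GUZ,MvZ,MO} in finite volume and in \cite{HsL2} on $\R^3$; see \cite{FMM} for general subcritical potentials. Its low energy tail has exponent $1/2$, and its ground state energy in a box of size $R$ is of order $-(\log R)^2$, see \cite{Lab,HsL1,MvZ}. In particular its heat trace has infinite expectation.

Rough magnetic fields have been studied in dimension two, where $A$ has regularity $0^-$. Morin and Mouzard \cite{MM} construct the operator on the torus and ask for the large volume asymptotics of its eigenvalues. Their method needs regularity above $-1/3$. Hsu \cite{Hsu} treats H\"older vector potentials on a box, and discusses white noise magnetic fields and the whole space as open directions. Barashkov, Chandra, Chevyrev, Koller and Mohamed \cite{BCCKM} refine the resolvent estimates of \cite{MM} in order to construct the abelian Higgs measure. They record the expectation that diamagnetism makes the tails much lighter than in the Anderson case.

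We confirm this expectation in dimension two. In dimension three we settle all three questions (whole space, tails, large volume), the last two up to constants, for every compact gauge group. To our knowledge the three-dimensional operator has not been treated in the literature.

\subsection{Assumptions and main results}
Repeated indices are summed. We write $D(x,r)$ for open balls, $D_r=D(0,r)$, and $|\cdot|$ for Euclidean and Hilbert--Schmidt norms. The following assumptions hold throughout, except in Theorem \ref{thm-plane}.
\begin{itemize}
\item[{\bf [H-$\fg$]}] $\fg\subset\mathfrak u(N)$ is a non-zero Lie algebra, and $(T_\alpha)$ is an orthonormal basis for some invariant inner product. The coupling constant is part of this choice and need not be small.
\item[{\bf [H-$\vartheta$]}] $\vartheta:\R^3\to[-1,1]$ is an even Schwartz function with $\vartheta(0)=1$. For $\eps\ge0$ we set
\[
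\Sigma_\eps(k)=(2\pi)^{-3}\vartheta(\eps k)^2|k|^{-2}\big(I-|k|^{-2}k\otimes k\big).
\]
\item[{\bf [H-$A$]}] $A=A^\alpha T_\alpha$, where the $A^\alpha$ are independent centred real Gaussian vector fields with covariance $\int\Sigma_0(k)e^{ik\cdot(x-y)}\d k$.
\end{itemize}
For $\eps\in(0,1]$ let $A_\eps=\vartheta(-i\eps\nabla)A$ and
\begin{equation}\label{Heps}
H_\eps=\nabla_{A_\eps}^*\nabla_{A_\eps}-c_\eps,\qquad c_\eps=\gamma_1(\eps)\,\mathsf C_1-\gamma_2(\eps)\,\mathsf C_2 .
\end{equation}
Here $\mathsf C_1=-\sum_\alpha T_\alpha^2$, $\mathsf C_2=\frac12\sum_{\alpha,\beta}(T_\alpha T_\beta+T_\beta T_\alpha)^2$, and
\[
\gamma_1(\eps)=\int\tr\Sigma_\eps(k)\d k,\qquad
\gamma_2(\eps)=\iint\tr\big(\Sigma_\eps(k)\Sigma_\eps(l)\big)\frac{|k+l|^2}{(1+|k+l|^2)^2}\d k\d l .
\]
These constants diverge like $1/\eps$ and $\log(1/\eps)$. The Hermitian matrix $c_\eps$ commutes with $\fg$, so it is scalar when $\fg$ acts irreducibly. For a bounded open set $O$, let $H_{\eps,O}$ be the Dirichlet realization of \eqref{Heps} and $\lambda_1^\eps(O)$ its lowest eigenvalue.

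\begin{THM}[The renormalized operator]\label{thm-op}
As $\eps\to0$, the following limits exist in probability and do not depend on $\vartheta$.
\begin{itemize}
\item[(i)] \emph{Bounded domains:} $H_{\eps,O}$ converges in the norm resolvent sense to a self-adjoint operator $H_O$, which is bounded below and has compact resolvent. Its lowest eigenvalue $\lambda^0_1(O)$ is the limit of $\lambda_1^\eps(O)$.
\item[(ii)] \emph{Whole space:} $H_\eps$ converges in the strong resolvent sense to a self-adjoint operator $H$.
\end{itemize}
\end{THM}

Let $p_t^\eps(x,y)$ be the kernel of $e^{-tH_\eps}$. With $Q=[-\frac12,\frac12]^3$, the integrated density of states is
\[
\cN(\lambda)=\E\Tr\big(\mathbf 1_Q\mathbf 1_{(-\infty,\lambda]}(H)\mathbf 1_Q\big).
\]
Our main result is the following.

\begin{THM}[The three-dimensional case]\label{thm-main}
There are $c,C>0$, depending only on $(T_\alpha)$, such that:
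\begin{itemize}
\item[(i)] \emph{Ground state energy:} for all $\eps\in[0,1]$ and $R,\lambda\ge1$,
\begin{equation}\label{tail-up}
\P\big(\lambda_1^\eps(D_R)\le-\lambda\big)\le CR^3e^{-c\lambda^{3/2}},
\end{equation}
and for $\lambda\ge C$,
\begin{equation}\label{tail-low}
\P\big(\lambda_1^0(D_1)\le-\lambda\big)\ge e^{-C\lambda^{3/2}} .
\end{equation}
\item[(ii)] \emph{Lifshitz tail:} $e^{-C\lambda^{3/2}}\le\cN(-\lambda)\le e^{-c\lambda^{3/2}}$ for $\lambda\ge C$.
\item[(iii)] \emph{Heat kernel:} let $t>0$ and $q\in[1,\infty)$. Then $p_t^\eps$ converges in $L^q(\P;C(\overline D_R\times\overline D_R))$, for every $R$, to a kernel $p_t^0$. Each $\psi\in C_c^\infty$ lies a.s.\ in the domain of $e^{-tH}$, and $e^{-tH}\psi=\int p_t^0(\cdot,y)\psi(y)\d y$. Moreover, with $C_q$ independent of $\eps\in[0,1]$ and of $t,x,y$,
\begin{equation}\label{HK}
\big(\E|p_t^\eps(x,y)|^q\big)^{1/q}\le C_q\,t^{-3/2}\exp\Big(C_qt^3-\frac{|x-y|^2}{5t}\Big).
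\end{equation}
\end{itemize}
\end{THM}

\begin{THM}[The two-dimensional case]\label{thm-plane}
On $(\R/2\pi\mathbb Z)^2$, let $A=i\nabla^\perp\Delta^{-1}\xi$, where $\xi$ is a real white noise with its spatial mean removed. Let $\lambda_1$ be the lowest eigenvalue of the operator $\lim_{\eps\to0}(\nabla_{A_\eps}^*\nabla_{A_\eps}-\E|A_\eps(0)|^2)$ of \cite{MM}. There are $c,C>0$ such that, for large $\lambda$,
\[
\exp\big(-Ce^{4\pi\lambda}\big)\le\P(\lambda_1\le-\lambda)\le\exp\big(-ce^{4\pi\lambda}\big).
\]
\end{THM}

\begin{REM}[About the results]
The frequencies $|k|\le\lambda$ contribute an amount of order $\lambda$ to $c_\eps$. If they are absent from a ball of radius of order $\lambda^{-1/2}$, this ball carries a state with energy of order $-\lambda$. About $\lambda^{3/2}$ degrees of freedom must be suppressed, which explains \eqref{tail-low}. The main work is to show that no other mechanism is cheaper.

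We do not identify the constant in front of $\lambda^{3/2}$. For non-abelian $\fg$, the results concern the Gaussian field of {\bf [H-$A$]} and not the interacting Yang--Mills measure.
\end{REM}

\begin{cor}\label{cor}
There are $c,C>0$ such that, almost surely for all large $R$,
\[
-C(\log R)^{2/3}\le\lambda_1^0(D_R)\le-c(\log R)^{2/3}.
\]
Moreover $e^{ct^3}\le\E\tr p^0_t(0,0)\le e^{Ct^3}$ for large $t$, so the power $t^3$ in \eqref{HK} is optimal.
\end{cor}

To prove \eqref{tail-up} we write the field as $a+b$. Here $b$ is the high frequency part of a typical sample, and $a$ contains the low frequencies and a large Cameron--Martin shift. We keep $\nabla_a^*\nabla_a$ as the reference operator and bound every term involving $b$ by its energy. For non-abelian $\fg$, the curvature term $[a_i,a_j]$ is too large for a direct estimate. We handle it with a frequency threshold that depends on the point, and with repeated covariant integrations by parts.

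Several ingredients come from earlier work. Reference operators with variable coefficients are used in \cite{BC,BCCKM,BCHZ} for planar gauge fields and in \cite{MP} for distributional drifts. Our corrector is a matrix version, written with the paraproducts of \cite{GIP}, of the exponential transform of \cite{HL}, which is applied to quadratic forms in \cite{MvZ,MO}. Combining Gaussian isoperimetry with a pathwise bound under shifts is the method of \cite{FO}. Deriving kernel bounds from the wave equation goes back to \cite{CGT}.

Section \ref{sec-prel} collects the tools and introduces the stochastic data. Section \ref{sec-local} builds the corrector and proves Theorem \ref{thm-op}(i). Section \ref{sec-tail} contains the central estimate, Proposition \ref{prop-key}, and proves Theorem \ref{thm-main}(i). The remaining three-dimensional statements are proved in Section \ref{sec-whole}, and Theorem \ref{thm-plane} in Section \ref{sec-plane}. Two technical lemmas are proved in the appendices.

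\section{Preliminaries}\label{sec-prel}
\subsection{Besov spaces and maximal functions}
We write $f=\sum_Kf_K$, $K\in\{\frac12,1,2,4,\dots\}$, for the Littlewood--Paley decomposition, and $\|f\|_{\cC^s}=\sup_KK^s\|f_K\|_\infty$. The symbol $O_s(\eta)$ denotes a distribution with $\cC^s$ norm $\lesssim\eta$, and $\|\cdot\|_p$ is the norm of $L^p(\R^3)$. In Bony's decomposition $fu=f\prec u+f\circ u+f\succ u$, matrix factors stay in the written order. By \cite[Section 2.8]{BCD},
\begin{gather*}
\|f\prec u\|_{\cC^s}\lesssim\|f\|_\infty\|u\|_{\cC^s},\qquad
\|f\prec u\|_{\cC^{r+s}}\lesssim\|f\|_{\cC^r}\|u\|_{\cC^s}\quad(r<0),\\
\|f\circ u\|_{\cC^{r+s}}\lesssim\|f\|_{\cC^r}\|u\|_{\cC^s}\quad(r+s>0),
\end{gather*}
and symmetrically for $\succ$. Fix $\kappa=1/100$ and $\sigma=\frac12+2\kappa$. We use Peetre's maximal function in the form
\[
M_Kf(z)=\sup_y\frac{|f(y)|}{1+K|z-y|},\qquad [f](z)=\sup_KK^{-\sigma}M_K(f_K)(z)\le\|f\|_{\cC^{-\sigma}} .
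\]
Let $K\ge1$, and let $f$ be bounded with spectrum in the $K$-th annulus. Then $K\partial_i\Delta^{-1}f$ is the convolution of $f$ with a rescaled Schwartz function, so that
\begin{equation}\label{peetre}
M_K(\partial_i\Delta^{-1}f)\le C_0K^{-1}M_Kf .
\end{equation}

\subsection{Gaussian and spectral tools}
The Cameron--Martin space of $A$ consists of the divergence-free fields $h\in L^6$ with $\nabla h\in L^2$. Its norm is $(\sum_\alpha\|\nabla h^\alpha\|_2^2)^{1/2}$. We use three facts about centred Gaussian measures.
\begin{itemize}
\item[(G1)] If $\P(\mathcal A)\ge\frac12$, the sum of $\mathcal A$ and the Cameron--Martin ball of radius $r$ has inner probability at least $1-e^{-r^2/2}$, see \cite{Bor}.
\item[(G2)] Closed symmetric convex sets are positively correlated. This is proved in \cite{Roy} in finite dimension, and extends by monotone limits to sets defined by countably many linear constraints.
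\item[(G3)] All moments are equivalent on a finite sum of Wiener chaoses. If the events $E,E'$ are generated by two Gaussian subspaces whose elements have correlation at most $\rho$, then $\P(E\cap E')\le(\P(E)\P(E'))^{1/(1+\rho)}$. Both facts follow from Nelson's hypercontractivity, see \cite[Chapter 5]{Jan}.
\end{itemize}
For smooth $\fg^3$-valued $a$ we have the diamagnetic inequality $|\nabla|\vp||\le|\nabla_a\vp|$. By \cite{Che}, $H_\eps$ is essentially self-adjoint on $C_c^\infty$ and its wave equation has unit propagation speed. That is, for $\psi\in C_c^\infty$, the function $\cos(s\sqrt{H_\eps})\psi$ is smooth and supported within distance $|s|$ of $\operatorname{supp}\psi$. Here $\cos(s\sqrt\mu)=\cosh(s\sqrt{-\mu})$ for $\mu<0$.

\subsection{Rescaling and stochastic data}
Let $\Lambda\ge\Lambda_0$, where $\Lambda_0$ is a large constant, and set
\[
g=\Lambda^{-1/2},\qquad\delta=g^{9/10},\qquad\text{so that}\quad\delta^3\le g^2 .
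\]
Implicit constants never depend on $\Lambda$ or $\eps$. In the variable $z=\Lambda x$, the operator $\Lambda^{-2}H_\eps$ becomes $\nabla_{\hat A}^*\nabla_{\hat A}-\Lambda^{-2}c_\eps$, where $\hat A(z)=\Lambda^{-1}A_\eps(z/\Lambda)$. The components of $\hat A$ have spectral density $g^2\Sigma_{\eps\Lambda}$. We split $\hat A=\tilde a+\tilde b$ into its independent parts with frequencies $|\xi|\le1$ and $|\xi|>1$, and define
\begin{gather*}
\tilde W=(1-\Delta)^{-1}\big(\tilde b_i\tilde b_i-\E[\tilde b_i\tilde b_i]\big),\qquad
\tilde Z=\partial_i\tilde W\partial_i\tilde W-\E[\partial_i\tilde W\partial_i\tilde W],\\
c^\sharp=-\E[\tilde b_i\tilde b_i+\partial_i\tilde W\partial_i\tilde W],\qquad c^\flat=\Lambda^{-2}c_\eps-c^\sharp .
\end{gather*}
These four objects are Hermitian. Let $\zeta$ equal $1$ on $D_{\Lambda^2}$ and vanish outside $D_{\Lambda^2+1}$, with derivatives bounded uniformly in $\Lambda$. Put $(a_0,b,W,Z)=\zeta\cdot(\tilde a,\tilde b,\tilde W,\tilde Z)$, and let $\cG_\eps^\Lambda$ be the event
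\begin{equation}\label{good}
\|a_0\|_{W^{1,\infty}}<\delta,\qquad\|b\|_{\cC^{-1/2-\kappa}}+\|\dv b\|_{\cC^{-1/2-\kappa}}<\delta,\qquad\|W\|_{\cC^{1-\kappa}}<\delta^2,\qquad\|Z\|_{\cC^{-\kappa}}<\delta^4 .
\end{equation}
We call $(a_0,b,W,Z,c^\flat)$ the \emph{data}, and equip them with the norms in \eqref{good}. The loss from $g$ to $\delta$ is affordable only in remainders. For the leading terms we use the weight
\[
\omega=1+g^{-1}\big([b]+[\dv b]\big)+g^{-2}\big([W]+[\nabla W]\big).
\]
The next lemma is proved in Appendix \ref{app-stoch}.

\begin{lemma}\label{lem-stoch}
For fixed $\Lambda$, the data converge in probability as $\eps\to0$. The limit does not depend on $\vartheta$, and we label it by $\eps=0$. Uniformly in $\eps\in[0,1]$ and $z$, for every $q<\infty$ and $f\in C_c^\infty$,
\begin{gather*}
1-\P(\cG_\eps^\Lambda)\lesssim_q\Lambda^{-q},\qquad\E\,\omega(z)^q\lesssim_q1,\qquad
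g^{-2}\E\Big|\int fb\Big|^2+g^{-4}\E\Big|\int fW\Big|^2\lesssim\|f\|_2^2,\\
c^\flat=-\E[\tilde a_i\tilde a_i]+O(g^4\log\Lambda)=O(g^2).
\end{gather*}
\end{lemma}

\section{The corrector and the local operators}\label{sec-local}
We write $X^{\rm s}$ and $X^{\rm a}$ for the Hermitian and anti-Hermitian parts of a matrix $X$. The point of the next lemma is that one change of unknown works for every background $a$.

\begin{lemma}\label{lem-corr}
On $\cG_\eps^\Lambda$, $\eps\in[0,1]$, there are matrix fields $U$, $B_i=B_i^{\rm a}$, $P=P^{\rm s}$ and $Y_i^\alpha$ such that
\begin{equation}\label{sizes}
U-I=O_{1-\kappa}(\delta^2),\qquad B-b,\ \ \dv(B-b),\ \ P+W,\ \ Y_i^\alpha+T_\alpha\partial_iW\ =\ O_{-\sigma}(\delta^3).
\end{equation}
They depend continuously on the data in these norms. For smooth $\fg^3$-valued $a$ and $\vp\in C_c^\infty$, set
\begin{equation}\label{Qa}
\mathcal Q_a(\vp)=\int\big|U\nabla_a\vp+[a,U]\vp\big|^2+2\re\<\nabla_{a,i}\vp,B_i\vp\>+\<\vp,P\vp\>+2a_i^\alpha\re\<\vp,Y_i^\alpha\vp\> .
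\end{equation}
If $\eps>0$, these fields are smooth with bounded derivatives, and for $\vp\in C_c^\infty(D_{\Lambda^2})$,
\begin{equation}\label{conj}
\int|\nabla_{a+b}(U\vp)|^2-\<U\vp,c^\sharp U\vp\>=\mathcal Q_a(\vp).
\end{equation}
\end{lemma}

\begin{proof}
\underline{Step 1: definitions and bounds.} By contraction, the equation $u=W+W\succ u$ has a unique solution $u=O_{1-\kappa}(\delta^2)$. If $\eps>0$, it lies in every $\cC^s$. Let $U=I+u$. Differentiating gives
\begin{equation}\label{du}
\partial_iu=(\partial_iW)U+r_i,\qquad r_i=W\succ\partial_iu-\partial_iW\prec u-\partial_iW\circ u=O_{1-2\kappa}(\delta^4).
\end{equation}
We define $b\cdot\nabla u$ by the following formula, which is an identity for smooth data:
\[
b\cdot\nabla u=b_i\succ\partial_iu+b_i\prec\partial_iu+\partial_i(b_i\circ u)-(\dv b)\circ u=O_{-\sigma}(\delta^3).
\]
Now set
\begin{gather*}
E_i=\partial_iu+b_iU,\qquad F=-(W+Z)U-(\partial_iW)r_i-\dv r-2\,b\cdot\nabla u,\\
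S_i=(U^*E_i)^{\rm s},\qquad B_i=(U^*E_i)^{\rm a},\qquad P=(U^*F)^{\rm s},\qquad Y_i^\alpha=[T_\alpha,u]^*E_i-T_\alpha S_i .
\end{gather*}
In each remaining product the regularities have positive sum. By \eqref{du},
\[
S_i=U^*(\partial_iW)U+(U^*r_i)^{\rm s},\qquad B_i=U^*b_iU+(U^*r_i)^{\rm a},
\]
and therefore
\[
\dv B=U^*(\dv b)U+2\big(U^*(b\cdot\nabla u)\big)^{\rm a}+\partial_i(U^*r_i)^{\rm a}.
\]
These formulas give \eqref{sizes} and the continuity.

\underline{Step 2: proof of \eqref{conj}.} On $D_{\Lambda^2}$ we have $\dv b=0$ and $-b_ib_i-c^\sharp=\Delta W-W+\partial_iW\partial_iW-Z$. By \eqref{du},
\[
\Delta u=(\Delta W+\partial_iW\partial_iW)U+(\partial_iW)r_i+\dv r .
\]
Hence $F=-(\partial_i+b_i)E_i-c^\sharp U$ on this ball. Since $\partial_i(U^*E_i)=E_i^*E_i+U^*(\partial_i+b_i)E_i$, we obtain there
\begin{equation}\label{Pid}
P=E_i^*E_i-U^*c^\sharp U-\dv S .
\end{equation}
Next, $\nabla_{a+b,i}(U\vp)=\big(U\nabla_{a,i}\vp+[a_i,U]\vp\big)+E_i\vp$. We expand the square and use $U^*E_i=S_i+B_i$, together with
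\[
2\re\int\<\nabla_{a,i}\vp,S_i\vp\>=-\int\<\vp,(\dv S)\vp\>-2\re\int\<\vp,a_iS_i\vp\> .
\]
With \eqref{Pid}, this gives \eqref{conj}.
\end{proof}

\begin{PROP}[Local operators]\label{prop-local}
On $\cG_\eps^\Lambda$, $\eps\in[0,1]$, the form
\begin{equation}\label{qhat}
\hat q(U\vp)=\mathcal Q_{a_0}(\vp)-\int\<U\vp,c^\flat U\vp\>
\end{equation}
extends to a closed semibounded form on $UH^1(\R^3)$. Let $H_\eps^\Lambda$ be $\Lambda^2$ times its operator, written in the variable $x=z/\Lambda$. Then:
\begin{itemize}
\item[(a)] $H_\eps^\Lambda\ge-\Lambda^2$, and $\|(H_\eps^\Lambda+\lambda)^{-1}\|_{L^2\to L^\infty}\lesssim\lambda^{-1/4}$ for $\lambda\ge2\Lambda^2$.
\item[(b)] If $\eps>0$, then $H_\eps^\Lambda=H_\eps$ on $C_c^\infty(D_\Lambda)$.
\item[(c)] $(H_\eps^\Lambda+2\Lambda^2)^{-1}:L^2\to L^2\cap L^\infty$ is norm continuous in the data. For open $O\subset D_\Lambda$, the restriction of $\hat q$ to $UH_0^1(\Lambda O)$ has a compact resolvent, which is norm continuous in the data.
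\end{itemize}
\end{PROP}

\begin{proof}
Write $B_i=\partial_j\Phi_{ij}+B_i^0$, where
\[
\Phi_{ij}=(1-\Delta)^{-1}(\partial_iB_j-\partial_jB_i),\qquad B_i^0=(1-\Delta)^{-1}(B_i-\partial_i\dv B).
\]
Both are $O(\delta)$ in $L^\infty$. Since $\Phi_{ij}=-\Phi_{ji}$, we have $\int\<\partial_i\vp,(\partial_j\Phi_{ij})\vp\>=-\int\<\partial_i\vp,\Phi_{ij}\partial_j\vp\>$. The other distributional terms of \eqref{qhat} have the form $\int\<\vp,f\vp\>$ with $f=O_{-\sigma}(\delta^2)$. For them we write $f=f_0-\Delta f_0$, with $f_0\in W^{1,\infty}$, and integrate by parts once. With $\mathcal D\vp=(\vp,\nabla\vp)$, this yields
\[
\hat q(U\vp)=\int|\nabla\vp|^2+\<\mathcal D\vp,\Gamma\mathcal D\vp\>,\qquad\Gamma=\Gamma^*,\quad\|\Gamma\|_\infty\lesssim\delta,
\]
where $\Gamma\in L^\infty$ is continuous in the data. Closedness, the lower bound and the statement on $UH_0^1(\Lambda O)$ follow, the last one by Lax--Milgram and Rellich. Item (b) follows from \eqref{conj} and the locality of the form.

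Let $\hat H$ be the operator of $\hat q$. For $\lambda\ge2$ and $J=(\lambda-\Delta)^{-1/2}$,
\[
(\hat H+\lambda)^{-1}=UJ(1+\Theta)^{-1}JU^*,\qquad\Theta=J\mathcal D^*\Gamma\mathcal DJ+\lambda J(U^*U-I)J .
\]
By Mikhlin's theorem, $\Theta$ has norm $O(\delta)$ on $L^2$ and on $L^4$. The kernel of $J$ has $L^{4/3}$ norm $C\lambda^{-1/8}$. Hence $J$ maps $L^2$ to $L^4$, and $L^4$ to $L^\infty$, with at most this norm. The Neumann series gives (c) and the bound $\lambda^{-1/4}$, which is invariant under the rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-op}(i)]
Every sequence $\eps_n\to0$ has a subsequence along which the data converge a.s.\ for all dyadic $\Lambda$, and for any other prescribed value of $\Lambda$. We call such a sequence \emph{regular}. By Borel--Cantelli, $\cG_0^\Lambda$ holds a.s.\ for all large dyadic $\Lambda$. Since the inequalities \eqref{good} are strict, $\cG_{\eps_n}^\Lambda$ then holds for large $n$. If $O\subset D_\Lambda$, the restricted form in (c) is, after rescaling, that of $H_{\eps_n,O}$. So these operators are uniformly semibounded and converge, in the norm resolvent sense, to the operator defined by the limit data.
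\end{proof}

\section{The ground state energy via a covariant reference operator}\label{sec-tail}
\subsection{A lower bound in a large background}
\begin{PROP}\label{prop-key}
Let $\eps>0$, $M\ge1$ and $a\in C_c^\infty(\R^3;\fg^3)$. Assume that $\cG_\eps^\Lambda$ holds and that
\[
g^3\int_{D_{1/g}}\omega^{28}\le M,\qquad g\|\nabla a\|_2^2\le M .
\]
Then $\mathcal Q_a(\vp)\ge-C_Mg^2\|\vp\|_2^2$ for all $\vp\in C_c^\infty(D_{1/g})$.
\end{PROP}

Note that $a$ may be of order one on the whole ball, and arbitrarily large in places. The proof uses the following lemma, proved in Appendix \ref{app-osc}.

\begin{lemma}\label{lem-osc}
There is $c_0\in(0,1)$ with the following property. Let $K\ge1$, and let $f$ be a bounded scalar function with spectrum in the $K$-th annulus. Let $\bar a$ be smooth and $\fg^3$-valued, and let $m$ be a locally Lipschitz matrix field vanishing where $|\bar a|>c_0K$. Then, for $\vp\in C_c^\infty$,
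\[
\Big|\int f\<\vp,m\vp\>\Big|\lesssim\frac1K\int M_Kf\,\Big(|m||\vp||\nabla_{\bar a}\vp|+\big(|\nabla m|+K^{-1}|\nabla\bar a||m|\big)|\vp|^2\Big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-key}]
By \eqref{sizes} and $\delta^3\le g^2$,
\begin{equation}\label{blocks}
M_K(B_K)+M_K((\dv B)_K)\lesssim g\omega K^\sigma,\qquad M_K(P_K)+M_K(Y_K)\lesssim g^2\omega K^\sigma .
\end{equation}
We estimate the last three terms of \eqref{Qa} one block at a time.

\underline{Step 1: the region where $a$ is small at scale $1/K$.} Let $K\ge1$. Let $\bar a_K$ be the convolution of $a$ with a standard mollifier supported in $D_{1/K}$, and set
\begin{gather*}
e_K(z)=\Big(K^3\int e^{-K|z-y|}|\nabla a(y)|^2\d y\Big)^{1/2},\qquad
\Omega_K=\{|\bar a_K|\le c_0K,\ e_K\le c_0K^2\},\\
\chi_K=\chi\big(K^{-1}|\bar a_K|+K^{-2}e_K\big),\qquad
\mu_K=\mathbf 1_{\Omega_K}|a-\bar a_K|\big(K+|a-\bar a_K|\big).
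\end{gather*}
Here $\chi:[0,\infty)\to[0,1]$ is Lipschitz, equal to $1$ on $[0,c_0/2]$ and to $0$ on $[c_0,\infty)$. We have $|\nabla\bar a_K|\lesssim e_K$ and $|\nabla e_K|\le Ke_K$. Therefore
\begin{equation}\label{chi}
|\nabla\chi_K|\lesssim K^{-1}e_K\mathbf 1_{\Omega_K}\le e_K^{1/2},\qquad1-\chi_K\lesssim K^{-1}\big(|\bar a_K|+e_K^{1/2}\big).
\end{equation}
We claim that
\begin{equation}\label{L2}
\|e_K\|_2+\|\mu_K\|_2\lesssim\|\nabla a\|_2 .
\end{equation}
The bounds for $e_K$ and for $K|a-\bar a_K|$ are immediate. For $z\in\Omega_K$ we have $K^3\int_{D(z,2/K)}|\nabla a|^2\lesssim e_K(z)^2\le K^4$. Hence, by the Sobolev--Poincar\'e inequality,
\[
K^3\int_{D(z,1/K)}|a-\bar a_K|^4\lesssim K^{-4}\Big(K^3\int_{D(z,2/K)}|\nabla a|^2\Big)^2\lesssim K^3\int_{D(z,2/K)}|\nabla a|^2 .
\]
Summing over a maximal $1/K$-separated subset of $\Omega_K$ proves \eqref{L2}. For $K=\frac12$ we set $\bar a_K$, $e_K$, $\chi_K$ and $\mu_K$ equal to zero.

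\underline{Step 2: admissible terms.} Let
\[
G_K=1+|a|^2+|\bar a_K|^2+g^{-1}\big(|\nabla a|+e_K+\mu_K\big).
\]
We call a term \emph{admissible} if its modulus is
\[
\lesssim K^{\sigma-1}\int g\omega\,G_K^{1/2}|\vp||\nabla_a\vp|+g^2\omega\,G_K|\vp|^2 .
\]
By \eqref{chi}, $1-\chi_K\lesssim K^{-1}G_K^{1/2}$. So, by \eqref{blocks}, the contributions of $(1-\chi_K)B_K$, $(1-\chi_K)P_K$ and $(1-\chi_K)Y_K$ to \eqref{Qa} are admissible. It remains to treat the parts multiplied by $\chi_K$, for $K\ge1$.

On $\Omega_K$ we have $|\nabla_{\bar a_K}\vp|\le|\nabla_a\vp|+K^{-1}\mu_K|\vp|$. Also $e_K+\mu_K\le gG_K$. Lemma \ref{lem-osc} thus shows that $\int f\<\vp,m\vp\>$ is admissible whenever $f$ has spectrum in the $K$-th annulus, $m$ vanishes outside $\Omega_K$, and
\begin{equation}\label{crit}
M_Kf\lesssim g\omega K^\sigma,\qquad|m|\lesssim\min(K,G_K^{1/2}),\qquad|\nabla m|\lesssim e_K .
\end{equation}
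We apply this to matrix-valued $f$ entry by entry, absorbing the elementary matrices into $m$.

\underline{Step 3: terms of order zero.} For $\chi_KP_K$ we use \eqref{crit} with $m=\chi_K$. For $\chi_KY_K$ we split $a=\bar a_K+(a-\bar a_K)$. The first part is covered by \eqref{crit} with $m=\chi_K\bar a_{K,i}^\alpha$. The second is $\lesssim K^{\sigma-1}\int g^2\omega\mu_K|\vp|^2$. All these terms are admissible.

\underline{Step 4: the first order term.} Write
\[
(B_i)_K=\partial_j\Psi_{ij}+\partial_i\Delta^{-1}(\dv B)_K,\qquad\Psi_{ij}=\Delta^{-1}(\partial_jB_i-\partial_iB_j)_K .
\]
By \eqref{peetre} and \eqref{blocks}, the gradient part is admissible, and $M_K\Psi\lesssim g\omega K^{\sigma-1}$. By \eqref{good} and \eqref{sizes}, also $\|\Psi\|_\infty\lesssim\delta K^{\sigma-1}$. We have
\[
\chi_K(\partial_j\Psi_{ij})\vp=\nabla_{a,j}(\chi_K\Psi_{ij}\vp)-\chi_K\Psi_{ij}\nabla_{a,j}\vp-\big((\partial_j\chi_K)\Psi_{ij}+\chi_K[a_j,\Psi_{ij}]\big)\vp .
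\]
Integrating by parts and using $\Psi_{ij}=-\Psi_{ji}$, we get
\begin{equation}\label{stream}
\begin{split}
\int\chi_K\<\nabla_{a,i}\vp,(\partial_j\Psi_{ij})\vp\>={}&\frac12\int\chi_K\big\<[\nabla_{a,i},\nabla_{a,j}]\vp,\Psi_{ij}\vp\big\>-\int\chi_K\<\nabla_{a,i}\vp,\Psi_{ij}\nabla_{a,j}\vp\>\\
&-\int\big\<\nabla_{a,i}\vp,\big((\partial_j\chi_K)\Psi_{ij}+\chi_K[a_j,\Psi_{ij}]\big)\vp\big\> .
\end{split}
\end{equation}
The last integral is admissible, because $|\nabla\chi_K|+|a|\lesssim G_K^{1/2}$. The second is $O(\delta K^{\sigma-1})\|\nabla_a\vp\|_2^2$. In the first, on $\Omega_K$,
\[
[\nabla_{a,i},\nabla_{a,j}]=\partial_ia_j-\partial_ja_i+[a_i,a_j]=[\bar a_{K,i},\bar a_{K,j}]+O(|\nabla a|+\mu_K).
\]
The error is $O(gG_K)$, so it gives an admissible term. The main part is covered by \eqref{crit}, with $f$ an entry of $K\Psi_{ij}$ and $m=K^{-1}\chi_K[\bar a_{K,i},\bar a_{K,j}]^*$.

\underline{Step 5: conclusion.} The first integrand of \eqref{Qa} is at least $\frac34|\nabla_a\vp|^2-Cg^2|a|^2|\vp|^2$. Since $\sigma<1$, we can sum over $K$. By Young's inequality, for $\Lambda_0$ large,
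\[
\mathcal Q_a(\vp)\ge\frac12\|\nabla_a\vp\|_2^2-Cg^2\int\omega^2G|\vp|^2,\qquad G=\sum_KK^{\sigma-1}G_K .
\]
By \eqref{L2}, H\"older's inequality and $\|\bar a_K\|_6\le\|a\|_6\lesssim\|\nabla a\|_2$,
\[
\Big(g^3\int_{D_{1/g}}G^2\Big)^{1/2}\lesssim1+g\|\nabla a\|_2^2\lesssim M .
\]
As $\frac12+\frac1{14}=\frac47$, it follows that $g^3\int_{D_{1/g}}(\omega^2G)^{7/4}\le C_M$. We rescale $D_{1/g}$ to the unit ball. Since $\frac74>\frac32$, the H\"older and Gagliardo--Nirenberg inequalities give
\[
Cg^2\int\omega^2G|\vp|^2\le\frac12\big\|\nabla|\vp|\big\|_2^2+C_Mg^2\|\vp\|_2^2 .
\]
The diamagnetic inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}(i)}
\begin{proof}[Proof of \eqref{tail-up}]
Let $\eps>0$. Let $\mathcal A$ be the set of fields $A$ for which $\cG_\eps^\Lambda$ holds and
\[
g^3\int_{D_{1/g}}\omega^{28}\le M,\qquad g\int_{D_{2/g}}\big(|\nabla\tilde a|^2+|\tilde a|^2\big)\le M .
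\]
Since $\E(|\nabla\tilde a|^2+|\tilde a|^2)\lesssim g^2$, Lemma \ref{lem-stoch} gives $\P(\mathcal A)\ge\frac12$ for a fixed large $M$.

Consider a field $A+h$, where $A\in\mathcal A$ and $h$ has Cameron--Martin norm at most $\Lambda^{3/4}$. After regularization and rescaling it becomes $\tilde a+\hat h+\tilde b$, where $\hat h$ is smooth and
\[
\|\hat h\|_6^2\lesssim\|\nabla\hat h\|_2^2\lesssim\Lambda^{-1}\Lambda^{3/2}=g^{-1}.
\]
Let $a=\eta(\tilde a+\hat h)$, where $\eta\in C_c^\infty(D_{2/g})$ equals $1$ on $D_{1/g}$ and $|\nabla\eta|\lesssim g$. Since $\|\nabla\eta\|_3\lesssim1$, we have $g\|\nabla a\|_2^2\lesssim M$. We apply \eqref{conj} and Proposition \ref{prop-key} with the data of $A$, and recall that $c^\flat=O(g^2)$. The rescaled form of the field $A+h$ is then at least $-Cg^2$ on $C_c^\infty(D_{1/g})$. In the original variable, (G1) gives
\[
\P\big(\lambda_1^\eps(D_{\Lambda^{-1/2}})<-C\Lambda\big)\le e^{-\Lambda^{3/2}/2}.
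\]

Now take $O(R^3\Lambda^{3/2})$ smooth real functions $\theta_j$, each supported in a ball of radius $\Lambda^{-1/2}$, with $\sum\theta_j^2=1$ on $D_R$ and $\sum|\nabla\theta_j|^2\lesssim\Lambda$. For $\psi\in C_c^\infty(D_R)$, the IMS localization formula reads
\[
\int\<\psi,H_\eps\psi\>=\sum_j\int\<\theta_j\psi,H_\eps\theta_j\psi\>-\sum_j\int|\nabla\theta_j|^2|\psi|^2 .
\]
By stationarity, $\P(\lambda_1^\eps(D_R)<-C\Lambda)\lesssim R^3\Lambda^{3/2}e^{-\Lambda^{3/2}/2}$ for all $\Lambda\ge\Lambda_0$. This proves \eqref{tail-up} for $\eps>0$. The case $\eps=0$ follows from Theorem \ref{thm-op}(i).
\end{proof}

\begin{proof}[Proof of \eqref{tail-low}]
Let $\eps=0$. Then the law of $g^{-1}\tilde a$ does not depend on $\Lambda$, and $-\E[\tilde a_i\tilde a_i]=\pi^{-2}g^2\mathsf C_1$. Let $v$ be a unit eigenvector of $\pi^{-2}\mathsf C_1$ with eigenvalue $4c_1>0$. Fix a real $\theta_0\in C_c^\infty$ with $\|\theta_0\|_2=1$ and $\|\nabla\theta_0\|_2^2\le c_1$, and put $\theta(z)=g^{3/2}\theta_0(gz)$.

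On a cube of small fixed side, the event $\{\sup|\tilde a|^2\le c_1g^2\}$ has a positive probability that does not depend on $\Lambda$. The support of $\theta$ is covered by $O(g^{-3})$ such cubes. Also $\P(\|a_0\|_{W^{1,\infty}}\le\delta/2)\ge\frac12$, by the moment bound of Appendix \ref{app-stoch}. By (G2), with probability at least $e^{-Cg^{-3}}$,
\begin{equation}\label{hole}
|\tilde a|^2\le c_1g^2\ \text{ on }\operatorname{supp}\theta,\qquad\|a_0\|_{W^{1,\infty}}\le\delta/2 .
\end{equation}
We condition on such a field $\tilde a$, which is independent of $(b,W,Z)$. By Lemma \ref{lem-stoch}, the variable
\[
X=\int\theta^2\big(2\re\<a_{0,i}v,b_iv\>-\<v,Wv\>\big)
\]
has second moment $O(\delta^2g^5)=o(g^6)$. So, for large $\Lambda$, both $\cG_0^\Lambda$ and $|X|\le g^3$ hold with conditional probability at least $\frac12$. Let $\mathcal E_\Lambda$ be the resulting event. Then $\P(\mathcal E_\Lambda)\ge\frac12e^{-C\Lambda^{3/2}}$.

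We evaluate \eqref{qhat} at $\vp=\theta v$. We have $\re\<v,B_iv\>=0$, and $|\int fw|\lesssim\|f\|_{\cC^{-\sigma}}\|w\|_{W^{1,1}}$. Hence, on $\mathcal E_\Lambda$, \eqref{sizes} and \eqref{hole} give
\begin{equation}\label{trial}
\hat q(U\theta v)=\|\nabla\theta\|_2^2+\int\theta^2|a_0v|^2+X-4c_1g^2+O(\delta^3)\le-\tfrac32c_1g^2 .
\end{equation}
Moreover $\|U\theta v\|_2=1+O(\delta^2)$. In the original variable, this trial function is supported in $Q\subset D_1$ and has Rayleigh quotient below $-c_1\Lambda$. It remains to take $\Lambda=\lambda/c_1$.
\end{proof}

\section{The operator on the whole space}\label{sec-whole}
Let $\eps>0$ and $\psi\in C_c^\infty$. Suppose that the closed $|s|$-neighbourhood of $\operatorname{supp}\psi$ lies in a ball $O$. The wave equation of a semibounded self-adjoint operator has unique solutions, so
\begin{equation}\label{wave}
\cos(s\sqrt{H_\eps})\psi=\cos(s\sqrt{H_{\eps,O}})\psi=\cos\big(s\sqrt{H_\eps^\Lambda}\big)\psi .
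\end{equation}
The second equality holds on $\cG_\eps^\Lambda$, provided that $O\subset D_\Lambda$. We also use the formula
\begin{equation}\label{transm}
e^{-\tau\mu}=\int k_\tau(s)\cos(s\sqrt\mu)\d s,\qquad k_\tau(s)=(4\pi\tau)^{-1/2}e^{-s^2/4\tau},\qquad\mu\in\R,\ \re\tau>0 .
\end{equation}

\subsection{Self-adjointness}
\begin{proof}[Proof of Theorem \ref{thm-op}(ii)]
Fix $\psi\in C_c^\infty$. By \eqref{wave} and \eqref{tail-up},
\[
\E\|\cos(s\sqrt{H_\eps})\psi\|_2^2\le C_\psi\,e^{C|s|^{3/2}} .
\]
By \eqref{wave} and Theorem \ref{thm-op}(i), $\cos(s\sqrt{H_\eps})\psi$ converges in $L^1(\P;L^2)$ to $\cos(s\sqrt{H_O})\psi$. This limit tends to $\psi$ as $s\to0$. By \eqref{transm} and dominated convergence, $e^{-\tau H_\eps}\psi$ converges in $L^1(\P;L^2)$ for $\re\tau>0$, and
\begin{equation}\label{tight}
\lim_{t\downarrow0}\lim_{\eps\to0}\E\|e^{-tH_\eps}\psi-\psi\|_2=0 .
\end{equation}
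Since $\|e^{isH_\eps}\psi-e^{-(t-is)H_\eps}\psi\|_2=\|\psi-e^{-tH_\eps}\psi\|_2$, the vectors $e^{isH_\eps}\psi$ converge as well. So do their Laplace transforms $(H_\eps\pm im)^{-1}\psi$, for $m\in\mathbb N$.

Along a subsequence, these resolvents converge strongly almost surely. By the resolvent identity their limits have a common range. For real $\mu$ we have $|\mu/(\mu+im)|\lesssim|1-e^{-\mu/m}|$, and hence
\[
\|im(H_\eps+im)^{-1}\psi-\psi\|_2\lesssim\|e^{-H_\eps/m}\psi-\psi\|_2 .
\]
By \eqref{tight}, the common range is dense. The Trotter--Kato theorem \cite[Theorem VIII.22]{RS} states that strong limits of resolvents at $\pm i$ with dense range are resolvents of a self-adjoint operator $H$. All the limits above are determined by the operators $H_O$. So $H$ depends neither on the subsequence nor on $\vartheta$.
\end{proof}

\subsection{Density of states}
For $\eps>0$, the spectral projections of $H_\eps$ on bounded sets have smooth kernels. Let $\nu_x(\mathrm d\mu)=\tr\mathbf 1_{\mathrm d\mu}(H_\eps)(x,x)$. For Borel $F$ that is locally bounded and decreases rapidly at $+\infty$,
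\begin{equation}\label{CS}
\|F(H_\eps)(\cdot,x)\|_2^2=\int|F|^2\d\nu_x,\qquad|F(H_\eps)(x,y)|^2\le\int|F|\d\nu_x\int|F|\d\nu_y .
\end{equation}

\begin{lemma}\label{lem-dos}
Let $n_\eps(\lambda)=\sup_{|x|\le1}\nu_x((-\infty,\lambda])$. For $q,\lambda\ge1$, uniformly in $\eps\in(0,1]$,
\[
\|n_\eps(\lambda)\|_{L^q(\P)}\le C_q\lambda^{3/2},\qquad\|n_\eps(-\lambda)\|_{L^q(\P)}\le C_qe^{-c\lambda^{3/2}/q}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda_*$ be the least dyadic $\Lambda\ge\Lambda_0$ for which $\cG_\eps^\Lambda$ holds. By Lemma \ref{lem-stoch}, its moments are bounded uniformly in $\eps$. Let $f(\mu)=\int\rho(s)\cos(s\sqrt\mu)\d s$, where $\rho\in C_c^\infty(-1,1)$ is an even probability density. Then $f\ge\frac12$ on $(-\infty,1]$, and $f$ decreases rapidly at $+\infty$.

Let $|x|\le1$ and $\lambda\ge2\Lambda_*^2$. The function $w_\lambda=f(H_\eps/\lambda)(\cdot,x)$ is smooth and supported in $D_2$. By \eqref{wave} and Proposition \ref{prop-local}(a),
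\[
\|w_\lambda\|_2\lesssim\|f(H_\eps^{\Lambda_*}/\lambda)\|_{L^1\to L^2}\lesssim\lambda^{3/4}.
\]
By \eqref{CS}, $n_\eps(\lambda)\lesssim(\lambda+\Lambda_*^2)^{3/2}$ for all $\lambda\ge0$. This gives the first bound.

For the second, let $\lambda\ge1$ and $w=w_{2\Lambda_*^2}$. If $\lambda_1^\eps(D_{\lambda+3})\ge-\lambda/4$, then \eqref{CS} and \eqref{wave}, with $s=\lambda$, give
\[
\tfrac14\cosh^2(\lambda^{3/2})\,\nu_x((-\infty,-\lambda])\le\|\cos(\lambda\sqrt{H_\eps})w\|_2^2\lesssim\cosh^2(\lambda^{3/2}/2)\,\Lambda_*^3 .
\]
Thus $n_\eps(-\lambda)\lesssim\Lambda_*^3e^{-\lambda^{3/2}}$. On the complementary event we use $n_\eps(-\lambda)\lesssim\Lambda_*^3$, the Cauchy--Schwarz inequality and \eqref{tail-up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(ii)]
Take a regular sequence $\eps_n$ along which the resolvents converge strongly a.s. Choose a continuous $F$ with $\mathbf 1_{(-\infty,-\lambda]}\le F\le\mathbf 1_{(-\infty,1-\lambda]}$. Then $F(H_{\eps_n})\to F(H)$ strongly. By Fatou's lemma and stationarity,
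\begin{equation}\label{fatou}
\cN(-\lambda)\le\liminf_n\E\,\nu_0((-\infty,1-\lambda]),
\end{equation}
where $\nu_0$ is taken at $\eps=\eps_n$. Lemma \ref{lem-dos} gives the upper bound.

For the lower bound we work on the event $\mathcal E_\Lambda$ of \eqref{trial}. Let $\psi_n\in C_c^\infty(Q)$ be the normalized trial function built from $\theta v$ and the data at $\eps_n$. Let $m_n$ be its spectral measure for $H_{\eps_n}$. By continuity in the data, $\psi_n\to\psi$ in $L^2$, and $\int\mu\d m_n\le-c_1\Lambda$ for large $n$. By \eqref{wave} and $H_{\eps_n}^\Lambda\ge-\Lambda^2$,
\[
\int\cos^2(\sqrt\mu/\Lambda)\d m_n\le\cosh^2 1,\qquad\text{so that}\qquad\int_{\mu<0}\mu^2\d m_n\lesssim\Lambda^4 .
\]
Let $\mathcal I=(-\infty,-c_1\Lambda/2]$. Since $\int_{\mathcal I}|\mu|\d m_n\ge c_1\Lambda/2$, the Cauchy--Schwarz inequality gives $m_n(\mathcal I)\gtrsim\Lambda^{-2}$. The measures $m_n$ converge weakly to the spectral measure of $\psi$ for $H$, and $\mathcal I$ is closed. Hence
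\[
\cN(-c_1\Lambda/2)\gtrsim\Lambda^{-2}\,\P(\mathcal E_\Lambda)\ge e^{-C\Lambda^{3/2}}.\qedhere
\]
\end{proof}

\subsection{Heat kernel estimates}
\begin{proof}[Proof of Theorem \ref{thm-main}(iii)]
Let $\eta\in C_c^\infty(-1,1)$ be even and equal to $1$ on $[-0.95,0.95]$. For $r\ge\sqrt t$ we split
\[
e^{-t\mu}=F_r(\mu)+R_r(\mu),\qquad F_r(\mu)=\int\eta(s/r)k_t(s)\cos(s\sqrt\mu)\d s .
\]
If $|s|\ge0.95r$, then $s^2/4\ge r^2/5+s^2/40$. For $\mu\ge0$ we integrate by parts four times in $s$, and for $\mu<0$ we integrate directly. This gives
\[
|R_r(\mu)|\lesssim e^{-r^2/5t}h_t(\mu),\qquad h_t(\mu)=(1+t\mu)^{-2}\mathbf 1_{\mu\ge0}+e^{Ct|\mu|}\mathbf 1_{\mu<0}.
\]
We also have $e^{-t\mu}\lesssim h_t(\mu)$. For $|x|\le1$,
\[
\int h_t\d\nu_x\lesssim\sum_{j\ge0}4^{-j}n_\eps(1+2^j/t)+\sum_{j\ge0}e^{Ct(j+1)}n_\eps(-j).
\]
By Lemma \ref{lem-dos}, the right-hand side has $L^q(\P)$ norm at most $C_qt^{-3/2}e^{C_qt^3}$. By stationarity the same holds in every unit ball. If $|x-y|\le\sqrt t$, \eqref{CS} gives \eqref{HK} directly. Otherwise we take $r=|x-y|$. Then $F_r(H_\eps)(x,y)=0$ by finite propagation speed, and we apply \eqref{CS} to $R_r$. This proves \eqref{HK} for $\eps>0$.

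The same bounds show that $p_t^\eps$ is bounded in every $L^q(\P;C(\overline D_R\times\overline D_R))$. They also show that the kernel of $R_r(H_\eps)$ tends to zero in this space as $r\to\infty$, uniformly in $\eps$. Fix $r$ and $\Lambda>R+r$. On $\cG_\eps^\Lambda$, the kernels of $F_r(H_\eps)$ and $F_r(H_\eps^\Lambda)$ agree on $D_R\times D_R$. With $L=H_\eps^\Lambda+2\Lambda^2$, write
\[
F_r(H_\eps^\Lambda)=L^{-1}\big(L^2F_r(H_\eps^\Lambda)\big)L^{-1}.
\]
By Proposition \ref{prop-local}(c), this is continuous in the data as an operator from $L^1$ to $L^\infty$. So its kernel is continuous in the data for the uniform norm. Since $\P(\cG_\eps^\Lambda)\to1$ as $\Lambda\to\infty$, uniformly in $\eps$, the family $p_t^\eps$ is Cauchy in probability. It is therefore Cauchy in $L^q(\P)$, and \eqref{HK} passes to the limit.

Finally, $e^{-tH_\eps}\psi$ converges in $L^1(\P;L^2)$, and its limit must be $w=\int p_t^0(\cdot,y)\psi(y)\d y$. Strong resolvent convergence gives $\chi(H)w=e^{-tH}\chi(H)\psi$ for all $\chi\in C_c(\R)$. Letting $\chi\uparrow1$ shows that $\psi$ is in the domain of $e^{-tH}$ and that $w=e^{-tH}\psi$.
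\end{proof}

\subsection{Large volume and large time}
\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{fatou}, $\E\tr p_t^0(0,0)\ge e^{t(\lambda-1)}\cN(-\lambda)$. Taking for $\lambda$ a small multiple of $t^2$, and using \eqref{HK} for the upper bound, proves the second claim. The lower bound on $\lambda_1^0(D_R)$ follows from \eqref{tail-up}, Borel--Cantelli along dyadic $R$, and monotonicity in $R$.

For the upper bound we first show that the restrictions of $A$ to $D(x,2)$ and $D(x',2)$ have correlation $\rho\lesssim r^{-1/2}$ when $r=|x-x'|$ is large. Let $f,f'$ be test fields supported in these two balls. The field $h=\E[A(f')A]$ has Cameron--Martin norm $\|A(f')\|_{L^2(\P)}$. Moreover $\Delta^2h=\curl\curl f'$ vanishes on $D(x,r/2)$. Interior estimates give
\[
\|h\|_{C^2(D(x,3))}\lesssim r^{-1/2}\|h\|_6\lesssim r^{-1/2}\|\nabla h\|_2 .
\]
By cutting off a local vector potential of $h$, we find a divergence-free $\tilde h$ that equals $h$ on $D(x,2)$ and satisfies $\|\nabla\tilde h\|_2\lesssim r^{-1/2}\|\nabla h\|_2$. Therefore
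\[
|\E A(f)A(f')|=\Big|\int f\cdot\tilde h\Big|\lesssim r^{-1/2}\|A(f)\|_{L^2(\P)}\|A(f')\|_{L^2(\P)} .
\]

Now let $\lambda=c(\log R)^{2/3}$, with $c$ so small that $E_x=\{\lambda_1^0(D(x,1))\le-\lambda\}$ has probability $p\ge1/R$. The event $E_x$ depends only on $A$ in $D(x,2)$, since we may use a compactly supported mollifier in Theorem \ref{thm-op}. Take $n\asymp R^{3/2}$ points of $D_{R-1}$ at mutual distances at least $\sqrt R$. By (G3), $\P(E_x\cap E_{x'})\le p^2R^{2\rho}$ with $\rho\lesssim R^{-1/4}$. By Chebyshev's inequality, the probability that none of these events occurs is at most
\[
(np)^{-1}+R^{2\rho}-1\lesssim R^{-1/5}.
\]
Borel--Cantelli along dyadic $R$ and domain monotonicity complete the proof.
\end{proof}

\section{The two-dimensional case}\label{sec-plane}
\begin{proof}[Proof of Theorem \ref{thm-plane}]
No corrector or rescaling is needed, and norms are now taken on the torus. Split $A_\eps=a_0+b$ into frequencies $|k|\le\Lambda$ and $|k|>\Lambda$. Write $b=i\nabla^\perp\Phi$ and $V=|b|^2-\E|b|^2$. The form of the regularized operator is $q_{a_0}(\psi)-\E|a_0|^2\|\psi\|_2^2$, where
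\[
q_a(\psi)=\int|\nabla_a\psi|^2+2\re\<\nabla_{a,i}\psi,b_i\psi\>+V|\psi|^2 .
\]
Moreover, with equality for $\eps=0$,
\[
\E|a_0|^2\le\gamma_\Lambda:=(2\pi)^{-2}\sum_{0<|k|\le\Lambda}|k|^{-2}=\frac{\log\Lambda}{2\pi}+O(1).
\]
We use \eqref{stream} with $\chi_K=1$; the commutators $[a_i,a_j]$ and $[a_j,\Psi_{ij}]$ now vanish. We also use $\||\psi|^2\|_{H^{1/2}}\lesssim\||\psi|\|_{H^1}^2$ and the diamagnetic inequality. For every smooth imaginary $a$, this gives
\begin{equation}\label{plane}
\big|q_a(\psi)-\|\nabla_a\psi\|_2^2\big|\lesssim\big(\|\Phi\|_\infty+\|V\|_{H^{-1/2}}\big)\big(\|\nabla_a\psi\|_2^2+\|\psi\|_2^2\big)+\|\Phi\|_4\|\nabla a\|_2\|\psi\|_8^2 .
\end{equation}
Uniformly in $\eps$, we have $\E\|\Phi\|_4\lesssim\Lambda^{-1}$, $\E\|\Phi\|_\infty\lesssim\E\|(1-\Delta)^{1/4}\Phi\|_8\lesssim\Lambda^{-1/2}$, $\E\|\nabla a_0\|_2\lesssim\Lambda$, and
\[
\E\|V\|_{H^{-1/2}}^2\lesssim\sum_{|k|,|l|>\Lambda}|k|^{-2}|l|^{-2}(1+|k+l|)^{-1}\longrightarrow0\qquad(\Lambda\to\infty).
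\]
By dominated convergence, $\Phi$ and $V$ converge in these norms as $\eps\to0$. By \eqref{plane}, the forms converge in norm on $H^1$ to a closed semibounded form. Its operator is the norm resolvent limit, that is, the operator of \cite{MM}, and the lowest eigenvalues converge.

\underline{Upper bound.} Fix a small $\eta$ and a large $M$. For large $\Lambda$, with probability at least $\frac12$,
\[
\|\Phi\|_\infty+\|V\|_{H^{-1/2}}\le\eta,\qquad\|\Phi\|_4\le M/\Lambda,\qquad\|\nabla a_0\|_2\le M\Lambda .
\]
Shift such a field by $h$ with $\|\nabla h\|_2\le\Lambda$, and apply \eqref{plane} with $a=a_0+h_\eps$. Then $\|\Phi\|_4\|\nabla a\|_2\le M(M+1)$. For every $\eta'>0$ we have $\|\psi\|_8^2\le\eta'\|\nabla|\psi|\|_2^2+C_{\eta'}\|\psi\|_2^2$. Hence $q_a(\psi)\ge-C\|\psi\|_2^2$. By (G1), and letting $\eps\to0$,
\[
\P(\lambda_1<-\gamma_\Lambda-C)\le e^{-\Lambda^2/2}.
\]

\underline{Lower bound.} Let $\eps=0$. The constant trial function gives $\lambda_1\le(2\pi)^{-2}\int(|a_0|^2+V)-\gamma_\Lambda$. In a real Fourier basis, $\int|a_0|^2=\sum_{0<|k|\le\Lambda}|k|^{-2}\xi_k^2$, with independent standard Gaussian variables $\xi_k$. This sum is $O(1)$ if $|\xi_k|\le|k|/\Lambda$ for all these $k$. That event has probability at least $\prod_k(c|k|/\Lambda)\ge e^{-C\Lambda^2}$. Independently, $\int V\le1$ with probability at least $\frac12$. So
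\[
\P(\lambda_1\le-\gamma_\Lambda+C)\ge e^{-C\Lambda^2}.
\]
Since $\Lambda^2\asymp e^{4\pi\gamma_\Lambda}$, the theorem follows.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem-stoch} (stochastic estimates)}\label{app-stoch}
\underline{Step 1: spectral densities.} Write $\<\xi\>=1+|\xi|$. In $\R^3$ we have $\<\cdot\>^{-2}*\<\cdot\>^{-2}\lesssim\<\cdot\>^{-1}$ and $\<\cdot\>^{-3}*\<\cdot\>^{-3}\lesssim\<\cdot\>^{-3+\kappa}$. The entries of $\tilde b$ have spectral density $\lesssim g^2\<\xi\>^{-2}$. By Wick's formula, those of $\tilde W$ have spectral density $\lesssim g^4\<\xi\>^{-5}$.

The field $\tilde Z$ has components in the fourth and second chaoses. The fourth has spectral density $\lesssim g^8\<\cdot\>^{-3}*\<\cdot\>^{-3}$. The second comes from a single contraction. By Cauchy--Schwarz, its kernel, as a quadratic form in the Fourier modes $\xi_1,\xi_2$ of $\tilde b$, is bounded by
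\[
Cg^2\int\<\eta\>^{-2}\<\xi_1+\eta\>^{-1}\<\xi_2-\eta\>^{-1}\d\eta\lesssim g^2\<\xi_1\>^{-1/2}\<\xi_2\>^{-1/2}.
\]
So its spectral density is also $\lesssim g^8\<\cdot\>^{-3}*\<\cdot\>^{-3}$. In summary, each of the fields $X=\tilde a,\tilde b,\tilde W,\tilde Z$ has spectral density $\lesssim\beta^2\<\xi\>^{-3-2s}$, with respectively
\[
(\beta,s)=(g,2),\quad(g,-\tfrac12),\quad(g^2,1),\quad(g^4,-\tfrac\kappa2).
\]
For $\tilde a$ there is an additional factor $|\xi|^{-2}$ on the unit ball, so we treat $a_0$ directly. The field $g^{-1}\tilde a$ and its derivatives have bounded Gaussian moments. Sobolev's embedding then gives $\E\|a_0\|_{W^{1,\infty}}^q\lesssim_q\Lambda^6g^q$ for $q>3$.

\underline{Step 2: norms.} Let $X$ be one of $\tilde b,\tilde W,\tilde Z$. By (G3),
\[
\Big\|\int fX\Big\|_{L^q(\P)}\lesssim_q\beta\|f\|_{H^{-3/2-s}} .
\]
This contains the bounds on $\int fb$ and $\int fW$. Multiplication by $\zeta$ is bounded on every Sobolev space, uniformly in $\Lambda$. Testing against the Littlewood--Paley kernels, which decrease rapidly, gives
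\begin{equation}\label{blockmom}
\|(\zeta X)_K(z)\|_{L^q(\P)}\lesssim_q\beta K^{-s}\big(1+\operatorname{dist}(z,\operatorname{supp}\zeta)\big)^{-4}.
\end{equation}
The same argument applies to $\dv b=\nabla\zeta\cdot\tilde b$, and to $\nabla W$ with $(\beta,s)=(g^2,0)$. Bernstein's inequality reads $\|f_K\|_\infty^q\lesssim K^3\|f_K\|_q^q$. Hence $\E\|\zeta X\|_{\cC^{s-\kappa/2}}^q\lesssim_q\Lambda^6\beta^q$ for large $q$. Markov's inequality gives $1-\P(\cG_\eps^\Lambda)\lesssim_q\Lambda^6g^{q/10}$, as required.

Each $f_K$ is its own convolution with a Schwartz kernel at scale $1/K$. So, for $q>3$, H\"older's inequality gives
\[
M_K(f_K)(z)^q\lesssim K^3\int|f_K(y)|^q(1+K|z-y|)^{-q}\d y .
\]
With \eqref{blockmom} and $\sigma>\frac12$, this yields $\E\,\omega(z)^q\lesssim_q1$.

As $\eps\to0$, the chaos kernels converge pointwise to limits that do not depend on $\vartheta$, and they are dominated as in Step 1. Dominated convergence in the estimates above gives the convergence of $(a_0,b,W,Z)$.

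\underline{Step 3: the constant.} Returning to the original frequencies, we find
\[
c^\flat=-\E[\tilde a_i\tilde a_i]-g^4\big(\gamma_2(\eps)-\gamma_2^\Lambda(\eps)\big)\mathsf C_2 .
\]
Here $\gamma_2^\Lambda$ is defined like $\gamma_2$, with the restriction $|k|,|l|>\Lambda$ and the denominator $(\Lambda^2+|k+l|^2)^2$. The integrand of $\gamma_2-\gamma_2^\Lambda$ is non-negative and dominated by its value at $\eps=0$. The integral of the latter is
\[
\lesssim\int_{|k|\le\Lambda}\frac{\mathrm dk}{|k|^2\<k\>}+\int|k|\Big(\frac1{(1+|k|^2)^2}-\frac1{(\Lambda^2+|k|^2)^2}\Big)\d k\lesssim\log\Lambda .
\]
This proves the bound on $c^\flat$ and its convergence.\qed

\section{Proof of Lemma \ref{lem-osc} (covariant integration by parts)}\label{app-osc}
Write $f=\partial_if_i$ with $f_i=\partial_i\Delta^{-1}f$. Since $\bar a_i$ is anti-Hermitian,
\[
\partial_i\<\vp,m\vp\>=\<\nabla_{\bar a,i}\vp,m\vp\>+\<\vp,m\nabla_{\bar a,i}\vp\>+\<\vp,(\partial_im)\vp\>+\<\vp,[\bar a_i,m]\vp\> .
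\]
Hence
\[
\Big|\int f\<\vp,m\vp\>\Big|\le\sum_i\int|f_i|\big(2|m||\vp||\nabla_{\bar a}\vp|+|\nabla m||\vp|^2\big)+\sum_i\Big|\int f_i\<\vp,[\bar a_i,m]\vp\>\Big| .
\]
The last three integrals have the same form as the left-hand side, so we iterate. After $n$ steps there are $3^n$ pairs $(f^{(n)},m^{(n)})$. By \eqref{peetre}, and because $|\bar a|\le c_0K$ wherever $m\ne0$,
\begin{gather*}
M_Kf^{(n)}\le(C_0/K)^nM_Kf,\qquad|m^{(n)}|\le(2c_0K)^n|m|,\\
|\nabla m^{(n)}|\le(2c_0K)^n\Big(|\nabla m|+\frac n{c_0K}|\nabla\bar a||m|\Big).
\end{gather*}
Choose $c_0$ with $6c_0C_0\le\frac12$. The remainder after $n$ steps is then at most $2^{-n}\int M_Kf\,|m||\vp|^2$, which tends to zero. The terms produced at step $n$ are bounded by $C(n+1)2^{-n}$ times the right-hand side of the lemma. Summing over $n$ completes the proof.\qed

\end{document}
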